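\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\mathem{\textbf}
\newcommand\tree{{\mathcal T}}
\newcommand\Stab{\mathsf{Stab}}
\newcommand\Aut{\mathsf{Aut}}
\newcommand\at{\mathbin{@}}
\newcommand\Prob{{\mathbb P}}
\newcommand\Exp{{\mathbb E}}
\newcommand\cW{{\mathcal W}}
\newcommand\cE{{\mathcal E}}
\newcommand\cC{{\mathcal C}}
\renewcommand\thepart{\Roman{part}}

\begin{document}
\title{On the Exact Word Growth of some\\ Groups of Tree Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rooted Trees, Spinal Groups, Grigorchuk Group, Intermediate Growth}

\begin{abstract}
We prove that the degree of growth of the first Grigorchuk group is exactly $e^{n^{\alpha_0}}$, $\alpha_0=0.7674\ldots$, and we find the degree of growth of every Grigorchuk $2$-group with a homogeneous defining sequence. For all spinal groups with a homogeneous sequence, on trees of any degree, we determine the logarithm of the growth function up to a power of $\log n$. When the sequence is periodic the growth exponent exists, and it is given by the formula of Bartholdi and \v Suni\'k with the best shortening constant.
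\end{abstract}
\maketitle

\section{Introduction}
The first groups of intermediate growth were found by Rostislav Grigorchuk~\cite{Gri84}, and the question of how fast they grow is as old as the groups. Upper bounds come from ``shortening lemmas''. For the first Grigorchuk group, Laurent Bartholdi~\cite{Bar98} and Roman Muchnik and Igor Pak~\cite{MP01} obtained in this way
\[\gamma(n)\precsim e^{n^{\alpha_0}},\qquad \alpha_0=\log2/\log\lambda=0.7674\ldots,\]
where $\lambda$ is the positive root of $x^3-x^2-2x-4$. Bartholdi and Zoran \v Suni\'k~\cite{BS01} extended this to the \mathem{spinal groups} $G_\omega$, which act on a tree of arbitrary degree $q$. Their $\eta$-Estimate says that, if the sequence $\omega$ is $r$-homogeneous, then
\begin{equation}\label{eq:BS}
\gamma_\omega(n)\precsim e^{n^\alpha},\qquad\alpha=\frac{\log q}{\log q-\log\eta_r},
\end{equation}
where $\eta_r$ is the positive root of $x^r+x^{r-1}+x^{r-2}-2$. Their lower bound has exponent $\log q/\log2q$.

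Lower bounds have been harder to improve. For the first Grigorchuk group the exponent $1/2$ was raised to $0.504$, $0.5157$ and $0.5207$ in~\cite{Leo00,Bar01,Bri08}. Then Anna Erschler and Tianyi Zheng~\cite{EZ20} constructed random walks with non-trivial Poisson boundary and deduced $\gamma(n)\ge\exp(n^{\alpha_0-o(1)})$. Their theorem covers the Grigorchuk $2$-groups whose sequence satisfies a frequency condition, in particular the torsion groups with a periodic sequence. Exact degrees of growth had been computed by Bartholdi and Erschler~\cite{BE12,BE14} for permutational wreath extensions of Grigorchuk groups. To our knowledge no exact degree was known for a spinal group itself, and no matching exponents were known for $q>2$.

The paper has two parts. The first recalls the groups and proves a few structural lemmas, and the second contains the estimates. These rest on two tools:
\begin{itemize}
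\item A ``descent inequality''. Let $\ell_m$ be the length needed to make independent choices below all the vertices of level $m$. Commutators push these choices $j$ levels down, at a price in $\ell_m$ that hardly depends on $j$, and about $q^j$ conjugates fill the new level. For the first Grigorchuk group this gives $\ell_{m+j}\le C2^j\ell_m+C^j\lambda^m$. As $\lambda>2$, one large value of $j$ yields $\ell_m=O(\lambda^m)$.
\item A ``mixing lemma''. A word that resists shortening can be cut into pieces that mix a level of the tree quickly. This supplies the conjugating elements when no explicit ones are at hand.
\end{itemize}

The results are the following:
\begin{itemize}
\item The first Grigorchuk group has degree of growth $e^{n^{\alpha_0}}$, and no Grigorchuk $2$-group grows more slowly (Theorem~\ref{thm:binary}).
\item The degree of growth of a Grigorchuk $2$-group is found exactly if $\omega$ is homogeneous. Its upper and lower growth exponents are found for every $\omega$ (Theorem~\ref{thm:binary}).
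\item For every spinal group with $\omega$ homogeneous, $\log\gamma_\omega(n)$ is determined up to a power of $\log n$ by the amount of shortening in the group (Theorem~\ref{thm:general}).
\item For every spinal group with $\omega$ periodic, the growth exponent exists. It is the number $\alpha$ in~\eqref{eq:BS} with $\eta_r$ replaced by the best shortening constant (Theorem~\ref{thm:periodic}).
\item The first Grigorchuk group has conjugacy growth $e^{n^{\alpha_0}}$, and its quotient acting on level $m$ has diameter of order $\lambda^m$ (Corollary~\ref{cor}).
\end{itemize}

\part{Spinal Groups}
\section{The Groups and their Growth}
\subsection{Tree automorphisms}
Let $q\ge2$ and $Y=\{0,\dots,q-1\}$. The tree $\tree$ is the set of finite words over $Y$, and $Y^m$ is its level $m$. Automorphisms act on the right, $x^g=g^{-1}xg$ and $[x,g]=x^{-1}x^g$. The \mathem{section} $g_v$ is defined by $(vw)g=(vg)(wg_v)$, so that $(gh)_v=g_vh_{vg}$. The pointwise stabilizer of $Y^m$ is $\Stab(m)$.

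We write $x\at v$ for the automorphism that sends each $vw$ to $v(wx)$ and fixes all other words. Such an automorphism is \mathem{supported below $v$}. We have
\[(x\at v)^g=x^{g_v}\at(vg),\qquad\text{and}\qquad[x\at v,g]=[x,g_v]\at v\quad\text{if }vg=v.\]

\subsection{The groups}
We follow~\cite{BS01}, up to the names of the letters. Let $A$ be a transitive permutation group on $Y$ and let $B$ be a finite group. Let $\omega=\omega_1\omega_2\dots$ be a sequence of epimorphisms $B\to A$, with kernels $K_1,K_2,\dots$. We always assume that $\bigcup_{i\ge n}K_i=B$ and $\bigcap_{i\ge n}K_i=1$ for all $n$. The sequence is \mathem{$r$-homogeneous} if any $r$ consecutive kernels cover $B$, and \mathem{homogeneous} if this holds for some $r$. Periodic sequences are homogeneous.

For $n\ge0$, let $G_n\le\Aut(\tree)$ be generated by $A$, acting on the first letter, and by $B$, where $b\in B$ acts as
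\[\prod_{k\ge1}\omega_{n+k}(b)\at0^{k-1}1.\]
The \mathem{spinal group} defined by $\omega$ is $G=G_\omega=G_0$. On a level $k\ge1$, the elements of $A$ have trivial sections. An element $b\in B\le G_n$ fixes $0^k$ and $0^{k-1}1$, its sections there are $b\in G_{n+k}$ and $\omega_{n+k}(b)$, and its other sections on that level are trivial.

The length $|g|$ of $g\in G_n$ is taken with respect to $A\cup B$. The growth function $\gamma_\omega(n)$ counts the $g\in G$ with $|g|\le n$. We write $f\precsim g$ if $f(n)\le g(Cn)$ for some $C$ and all $n\ge1$, and $f\sim g$ if $f\precsim g\precsim f$. The class of $\gamma_\omega$ is the \mathem{degree of growth}. For integers $n$, submultiplicativity gives
\begin{equation}\label{eq:submult}
\log\gamma_\omega(\ell)\le\lceil\ell/n\rceil\log\gamma_\omega(n).
\end{equation}
The letter $C$ stands for constants that may change from line to line. They may depend on $\omega$, but never on a level or on a group element.

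\subsection{Shortening}
For $g\in G_n$ put
\[\Sigma_m(g)=\sum_{v\in Y^m}|g_v|.\]
This function of $g$ is subadditive, so $\Sigma_m(g)\le2|g|$.

Let $\omega$ be $r$-homogeneous. By the $\eta$-Shortening Lemma of~\cite[Section~6]{BS01}, the groups $G_n$ carry weighted word lengths $\partial$ such that $\sum_{y\in Y}\partial(g_y)\le\eta_r(\partial(g)+1)$. Here $\eta_r<1$, and the weights of the generators lie in a finite subset of $(0,1)$ that depends only on $r$. By iteration,
\begin{equation}\label{eq:short}
\Sigma_i(g)\le C(\eta_r^i|g|+q^i)\qquad\text{for all $n,i\ge0$ and $g\in G_n$}.
\end{equation}

\section{Some Tools}
Only the first subsection is needed for the Grigorchuk $2$-groups.

\subsection{Lifting and counting}
\begin{lemma}[Lifting]\label{lem:lift}
For $u,u'\in Y^j$ and $h\in G_{n+j}$ there is $g\in G_n$ with $ug=u'$, $g_u=h$ and $|g|+1\le3^j(|h|+1)$.
\end{lemma}
\begin{proof}
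By induction it is enough to treat $j=1$. Take $a\in A$ sending the letter $1$ to $0$. The elements $b$ and $b^a$ fix $0$, with sections $b$ and $\omega_{n+1}(b)$. So some element of length at most $3|h|$ fixes $0$ with section $h$. Multiply it on both sides by suitable elements of $A$.
\end{proof}

\begin{lemma}[Counting]\label{lem:count}
At most $e^{C(q^m+N)}$ elements $g\in G$ satisfy $\Sigma_m(g)\le N$.
\end{lemma}
\begin{proof}
There are at most $(q!)^{q^m}$ possible actions on $Y^m$. The sections on that level, written one after another with separators, form a word of length at most $N+q^m$ over a fixed alphabet. These data determine $g$.
\end{proof}

\subsection{Normal subgroups}
In the rest of this section $\omega$ is $r$-homogeneous. For $H\trianglelefteq G_n$ and $u\in Y^k$ put $\pi_kH=\{g_u\mid g\in H,\ ug=u\}$. By Lemma~\ref{lem:lift} this is a normal subgroup of $G_{n+k}$ that does not depend on $u$. We have $\pi_{k+l}=\pi_l\pi_k$ and $\pi_kG_n=G_{n+k}$.

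\begin{lemma}\label{lem:full}
If $H\trianglelefteq G_n$ moves a vertex of level $k$, then $\pi_{k+r}H=G_{n+k+r}$.
\end{lemma}
\begin{proof}
Some $\pi_iH$ with $i<k$ moves a vertex of level $1$, so we may assume $k=1$. Then each letter is moved by some $x\in H$. For $b\in B$, the commutator $[b,x]\in H$ fixes level $1$, and its section at $y\in Y$ is $b_y^{-1}$ times a conjugate of $b_{yx^{-1}}$.

If $x$ moves $0$ and $b\in K_{n+1}$, the section at $0$ is $b^{-1}$. If $x$ moves $1$ and $b\notin K_{n+1}$, the section at $1$ is $\omega_{n+1}(b)^{-1}$ times an element of $\Stab(1)$. Hence $\pi_1H$ contains $K_{n+1}$, and it again moves a vertex of level $1$. It also contains $H\cap B$. By induction $\pi_rH\supseteq K_{n+1}\cup\dots\cup K_{n+r}=B$, and then $\pi_{r+1}H\supseteq A\cup B$.
\end{proof}

Let $K^1,\dots,K^s$ be the distinct subgroups among the kernels $K_1,K_2,\dots$, and let $H_n^i$ be the normal closure of $K^i$ in $G_n$. Define
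\[P_n^0=G_n,\qquad P_n^i=[P_n^{i-1},H_n^i],\qquad P_n=P_n^s.\]

\begin{corollary}\label{cor:full}
There is an integer $c$ such that $\pi_cP_n=G_{n+c}$ for all $n$.
\end{corollary}
\begin{proof}
All kernels have the same order, and $K_{n+1},\dots,K_{n+r}$ are not all equal, so one of them does not contain $K^i$. Thus $H^i_n$ moves a vertex of level $r+1$, and $\pi_{2r+1}H_n^i=G_{n+2r+1}$.

Now suppose $\pi_kH=\pi_kH'=G_{n+k}$. Then $\pi_k[H,H']$ contains $[G_{n+k},G_{n+k}]$, which moves a vertex of level $2$ by the previous proof. So $\pi_{k+r+2}[H,H']=G_{n+k+r+2}$. Apply this $s$ times.
\end{proof}

\subsection{Elements of small support}
The next lemma is a variant of the usual commutator argument for branch groups (see~\cite{Gri00}). The conjugating elements in it are known only approximately, yet the support of the result is controlled exactly.

\begin{lemma}[Isolation]\label{lem:isol}
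Let $0\le k_0\le k$ and $e\ge0$. Suppose that a symmetric set $X\subseteq G_n$ contains
\begin{enumerate}
\item[(a)] for each $b\in B$, an element $x_b$ that fixes $0^{k_0}$ with section $b$;
\item[(b)] for each $h\in G_{n+k}$, an element supported below $0^{k_0}$ that fixes $0^k$ with section congruent to $h$ modulo $\Stab(e)$.
\end{enumerate}
Then for each $p\in P_{n+k}$ there is $p'\equiv p$ modulo $\Stab(e)$ such that $p'\at0^k$ is a product of at most $C_e$ elements of $X$. The constant $C_e$ does not depend on $n,k_0,k$ or $X$.

Moreover, $P_{n+k}\at u\le G_n$ for all $u\in Y^k$.
\end{lemma}
\begin{proof}
For $1\le l\le k$, let the $l$-th shell be the set of words that begin with $0^{l-1}y$ for some $y\ne0$. The elements in (a) and (b) fix $0^k$, so they preserve each shell. Those in (b) are trivial on the shells $l\le k_0$. The element $x_b$ is trivial on each shell $l>k_0$ with $b\in K_{n+l}$, and its section at $0^k$ is $b$.

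We show by induction on $i$ that each $p\in P^i_{n+k}$ is congruent to the section at $0^k$ of a bounded product $x$ of elements of $X$, where $x$ fixes $0^k$ and is trivial on all shells with $l\le k_0$ or $K_{n+l}\in\{K^1,\dots,K^i\}$. For $i=0$ this is (b).

The group $P^i_{n+k}$ is generated by the commutators $[p,b^h]$ with $p\in P^{i-1}_{n+k}$, $b\in K^i$ and $h\in G_{n+k}$. Modulo $\Stab(e)$, each of its elements is a product of at most $|\Aut(\tree):\Stab(e)|$ of them. Let $x$ correspond to $p$ by induction, and let $y$ correspond to $h$ by (b). Then $[x,x_b^y]$ has section congruent to $[p,b^h]$, and it is trivial on every shell on which $x$ or $x_b$ is trivial. This completes the induction. For $i=s$ all shells are covered.

For the last claim, run the same argument with $X=G_n$ and $k_0=0$, with equalities in place of congruences and no bound on the number of factors. Then move $0^k$ to $u$ by Lemma~\ref{lem:lift}.
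\end{proof}

\part{Sharp Estimates}
\section{The Word Growth of the Grigorchuk $2$-groups}
A \mathem{Grigorchuk $2$-group} is a spinal group with $q=2$, $A=\{1,a\}$ and $B$ the Klein four-group. Let $x_n$ be the non-trivial element of $K_n$. We write an element of $\Stab(1)$ as the pair of its sections at $0$ and $1$. Thus in $G_{n-1}$ we have $x_n=(x_n,1)$, and $y=(y,a)$ for the two other letters $y\in B\setminus\{1\}$. The \mathem{first Grigorchuk group} is the one for which $x_n$ runs cyclically through the three letters.

For $y\in B\setminus\{1\}$ define integers $\mu_m(y)$ by $\mu_0(y)=1$ and
\[\mu_m(y)=\begin{cases}2\mu_{m-1}(y)&\text{if }y\ne x_m,\\ L_{m-1}&\text{if }y=x_m,\end{cases}
\qquad\text{where }L_m=\sum_y\mu_m(y).\]

\begin{theorem}[Exact Estimate]\label{thm:binary}
Let $G_\omega$ be a Grigorchuk $2$-group.
\begin{enumerate}
\item If $\omega$ is homogeneous, then $C^{-1}2^m\le\log\gamma_\omega(L_m)\le C2^m$ for all $m\ge1$.
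\item For every $\omega$ we have $e^{-C\sqrt m}\,2^m\le\log\gamma_\omega(L_m)\le Cm2^m$ for all $m\ge1$.
\item For every $\omega$ we have $e^{n^{\alpha_0}}\precsim\gamma_\omega(n)$. For the first Grigorchuk group,
\[\gamma_\omega(n)\sim e^{n^{\alpha_0}}.\]
\end{enumerate}
\end{theorem}

We shall see that $2\le L_{m+1}/L_m\le3$. Hence (1) determines the degree of growth. By (2), the upper and lower limits of $\log\log\gamma_\omega(n)/\log n$ are those of $m\log2/\log L_m$. The new part of the theorem is the lower bounds. The upper bounds use the weights of~\cite{Bar98,MP01,BE14}, and we include their short proof.

\subsection{The numbers $L_m$}
Put $\delta_m(y)=L_m-2\mu_m(y)$ and $\rho_m=L_m/\min_y\mu_m(y)$.

\begin{lemma}\label{lem:L}
\begin{enumerate}
\item $\delta_m(y)>0$, $2L_m\le L_{m+1}\le3L_m$ and $\rho_m\le3+2m$.
\item $L_m\le C\lambda^m$, and $L_m\ge C^{-1}\lambda^m$ for the first Grigorchuk group.
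\item If $\omega$ is $r$-homogeneous, then $L_{m+r}\ge\frac762^rL_m$ and $\rho_m\le3^r$.
\end{enumerate}
\end{lemma}
\begin{proof}
The three numbers $\delta_m(y)$ have sum $L_m$. For $x=x_{m+1}$ and $y\neq x$,
\[L_{m+1}=2L_m+\delta_m(x),\qquad\delta_{m+1}(x)=\delta_m(x),\qquad\delta_{m+1}(y)=2\delta_m(y)+\delta_m(x).\]
This gives the first two claims of (1). Let $u_1\le u_2\le u_3$ be the values of $\mu_m$. Those of $\mu_{m+1}$ are, in increasing order, $2u_i,2u_j,u_1+u_2+u_3$ for some $i<j$. So the ratio $u_3/u_1$ increases by at most $1/2$ at each step, and the bound on $\rho_m$ follows.

The new triple is bounded coordinatewise by $(2u_2,2u_3,u_1+u_2+u_3)$. Equality holds when $x_{m+1}$ has the least value of $\mu_m$, which is the case at every step for the first Grigorchuk group. This non-negative linear map has the positive eigenvector $(4,2\lambda,\lambda^2)$, with eigenvalue $\lambda$. This proves (2).

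For (3), choose $y$ with $\delta_m(y)\ge L_m/3$, and the least $i\ge1$ with $x_{m+i}=y$. Then $i\le r$ and $L_{m+i}\ge2^iL_m+2^{i-1}\delta_m(y)\ge\frac762^iL_m$. If $m\ge r$, each $y$ is one of $x_{m-r+1},\dots,x_m$, so $\mu_m(y)\ge L_{m-r}\ge3^{-r}L_m$. If $m<r$ then $\rho_m\le L_m\le3^r$.
\end{proof}

\subsection{Simultaneous conjugation}
The substitutions in the next proof are due to Bartholdi and Erschler~\cite{BE12,BE14}. They are also used in~\cite{EZ20}.

\begin{lemma}\label{lem:diag}
For each $m$ there are $e_v\in A$, $v\in Y^m$, such that the maps $\iota_v(g)=g^{e_v}\at v$ have the following property. For each $h\in G_m$ there are $\hat h\in G$ with $|\hat h|\le6L_m|h|$ and a permutation $v\mapsto v'$ of $Y^m$ such that
\[\iota_v(g)^{\hat h}=\iota_{v'}(g^h)\qquad\text{for all $v\in Y^m$ and $g\in\Aut(\tree)$}.\]
\end{lemma}
\begin{proof}
Let $\Phi$ be the free group on the three syllables $ay$, $y\in B\setminus\{1\}$. Write $B=\{1,x,y,z\}$ with $x=x_n$, and define an endomorphism of $\Phi$ by
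\[\zeta_n(ax)=ay\,ax\,az,\qquad\zeta_n(ay)=ay\,ay,\qquad\zeta_n(az)=az\,az.\]
In $G_{n-1}$ we compute $ayay=(ay,ya)$, $azaz=(az,za)$ and
\[ay\,ax\,az=(a,y)(x,1)(a,z)a=(ax,xa)\cdot(a,a)a.\]

Let $\kappa_0(g)=(g,1)$ and $\kappa_1(g)=(1,g^a)$. Conjugation by $(w,w^a)$ sends $\kappa_i(g)$ to $\kappa_i(g^w)$. Conjugation by $(a,a)a$ exchanges $\kappa_0(g)$ and $\kappa_1(g)$. So for each $w\in\Phi$ there is a permutation $i\mapsto i'$ of $\{0,1\}$ with $\kappa_i(g)^{\zeta_n(w)}=\kappa_{i'}(g^w)$ for all $g$. Here $w$ is read in $G_n$ and $\zeta_n(w)$ in $G_{n-1}$.

The $2^m$ compositions $\kappa_{i_1}\circ\dots\circ\kappa_{i_m}$ have the form $g\mapsto g^{e_v}\at v$, one for each $v\in Y^m$. These are the maps $\iota_v$. Since $x=(ay)^{-1}(az)$ and $a=(ax)x$, and similarly for $y$ and $z$, the element $h$ is represented by some $w\in\Phi$ of length at most $3|h|$. Take $\hat h=\zeta_1\cdots\zeta_m(w)$. The length bound holds because $\zeta_1\cdots\zeta_m(ay)$ has $\mu_m(y)$ syllables for each letter $y$.
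\end{proof}

\subsection{The descent inequality}
Put $x_0=x_1$ and $t_n=(x_na)^2\in G_n$. Then $t_n^a=t_n^{-1}$. If $x_{n+1}=x_n$ then $t_n=(x_n,x_n)$, and otherwise $t_n=(x_na,ax_n)$. Hence $t_n\ne1$, and
\begin{align}
[t_n,y]&=t_{n+1}\at1&&\text{if $x_{n+1}=x_n$ and $y\in B\setminus\{1,x_n\}$},\label{eq:same}\\
[t_n,x_{n+1}]&=t_{n+1}^{-1}\at0&&\text{if $x_{n+1}\ne x_n$}.\label{eq:diff}
\end{align}
In both cases $t_{n+1}\at0$ is a product of two conjugates of $t_n^{\pm1}$ by elements of length at most $2$. By Lemma~\ref{lem:lift} and induction on $j$,
\begin{equation}\label{eq:deep}
t_{n+j}\at0^j\in G_n\qquad\text{and}\qquad|t_{n+j}\at0^j|\le12\cdot3^j.
\end{equation}

Let $E(n,j)\subseteq G_n$ be the set of all products $\prod_{u\in Y^j}t_{n+j}^{\varepsilon_u}\at u$ with $\varepsilon_u\in\{-1,0,1\}$. Let $\ell_m$ be the greatest length of an element of $E(0,m)$. Then
\begin{equation}\label{eq:many}
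\gamma_\omega(\ell_m)\ge2^{2^m}.
\end{equation}

\begin{lemma}\label{lem:list}
Let $j\ge1$ and $h_1,\dots,h_N\in G_n$. Suppose that each element of $E(n,j)$ can be written as $(t_n^{\varepsilon_1})^{h_1}\cdots(t_n^{\varepsilon_N})^{h_N}$ with $\varepsilon_i\in\{-1,0,1\}$. Then
\[\ell_{n+j}\le N\ell_n+12L_n\sum_i|h_i|.\]
\end{lemma}
\begin{proof}
The set $E(n,j)$ is invariant under conjugation by $a$. So an element of $E(0,n+j)$ has the form $\prod_{v\in Y^n}\iota_v(f_v)$ with $f_v\in E(n,j)$. Expand each $f_v$. Factors at different vertices commute, so we obtain
\[\prod_{i=1}^N\ \prod_{v\in Y^n}\iota_v\big((t_n^{\varepsilon_{i,v}})^{h_i}\big).\]
By Lemma~\ref{lem:diag}, the $i$-th inner product is the conjugate by $\hat h_i$ of an element of $E(0,n)$.
\end{proof}

\begin{proposition}[Descent]\label{prop:descent}
There is an absolute constant $C$ such that
\[\ell_{n+j}\le C2^j\ell_n+C^jL_n\qquad\text{for all $n\ge0$ and $j\ge1$}.\]
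\end{proposition}
\begin{proof}
In three special cases we find a list as in Lemma~\ref{lem:list}, with $N\le8\cdot2^j$ and $|h_i|\le C3^j$. Then we reduce the general case to these.

\emph{Case 1: $j=1$.} By~\eqref{eq:same} and~\eqref{eq:diff}, each of the four elements $t_{n+1}^{\pm1}\at u$, $u\in Y$, is a product of two conjugates of $t_n^{\pm1}$ by elements of bounded length. Concatenate the four lists.

\emph{Case 2: $x_n=x_{n+1}=\dots=x_{n+j}=x$.} Then $x=x\at0^j$ in $G_n$. Let $y$ be another letter. The group $\langle a,y\rangle$ is transitive on $Y^j$, as in the proof of Lemma~\ref{lem:lift}. In its Schreier graph on $Y^j$, the only edges with non-trivial section are the $y$-loops at $0^j$ and $0^{j-1}1$, and the latter has section $a$. So each $u\in Y^j$ can be reached from $0^j$, with section $1$ and also with section $a$, by a word in $a,y$ of length less than $2^{j+1}$.

Since $y$ commutes with $x$, it follows that $x\at u$ and $x^a\at u$ occur among the involutions $z_i=x^{(ya)^i}$, $|i|\le2^j$. Hence one of $t_{n+j}^{\pm1}\at u$ equals $z_iz_{i'}$ with $i<i'$, where $z_i$ and $z_{i'}$ are supported below $u$. A product of such elements over a set of vertices $u$ can be reordered as $z_{i_1}z_{i_2}\cdots z_{i_{2k}}$ with $i_1<\dots<i_{2k}$. By telescoping, this is a subproduct of the sequence
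\[z_iz_{i+1}=t_n^{(ya)^i},\qquad-2^j\le i<2^j.\]
Every element of $E(n,j)$ is one such product times the inverse of another.

\emph{Case 3.} Put $n^*=n+1$ if $x_{n+1}=x_n$, and $n^*=n+2$ otherwise. Let $x=x_{n^*}$. Suppose that $k=n+j$ satisfies $k>n^*$ and $x_k=x\ne x_{k-1}$.

If $n^*=n+1$, let $f=t_n=(x,x)$. Otherwise let $f=[t_n,x]$, which fixes $0$ with section $[x_na,x]=x^ax=(x,x)$. In both cases $f$ fixes $0^{n^*-n}$, and hence $0^{j-1}$, with section $x$. By~\eqref{eq:diff},
\[[t_{k-1}\at0^{j-1},f]=[t_{k-1},x]\at0^{j-1}=t_k^{-1}\at0^j.\]
By~\eqref{eq:deep}, the left side is a product of at most four conjugates of $t_n^{\pm1}$ by elements of length at most $C3^j$. By Lemma~\ref{lem:lift} the same holds for each $t_k^{\pm1}\at u$, $u\in Y^j$. Concatenate these $2^{j+1}$ lists.

\emph{The general case.} As $L_{n+j}\le3^jL_n$, a bounded number of inequalities of the required form combine into one, with a larger constant. So it suffices to pass from $n$ to $n'=n+j$ in boundedly many steps of the three kinds.

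If $n'-n\ge2$, let $x=x_{n^*}$. Let $k'$ be the last index in $[n^*,n']$ with $x_{k'}=x$, and let $k\ge n^*$ be least with $x_k=\dots=x_{k'}$. We pass from $n$ to $k$ by Case~3 if $k>n^*$, and by at most two uses of Case~1 if $k=n^*$. If $k'>k$ we then pass to $k'$ by Case~2. The letter $x$ occurs among $x_{n+1},\dots,x_{n'}$ but not among $x_{k'+1},\dots,x_{n'}$. So after at most three such rounds we are within distance $1$ of $n'$, and Case~1 finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:binary} (Exact Estimate)}
We begin with the lower bounds. Let $C$ be the constant of Proposition~\ref{prop:descent}.

Fix $j$ with $C2^j\le\lambda^j/2$. By Lemma~\ref{lem:L}(2), $\ell_{n+j}/\lambda^{n+j}\le\frac12\ell_n/\lambda^n+O(1)$. Thus $\ell_m=O(\lambda^m)$, and~\eqref{eq:many} gives $e^{n^{\alpha_0}}\precsim\gamma_\omega(n)$.

If $\omega$ is homogeneous, Lemma~\ref{lem:L}(3) provides $j$ with $C2^jL_n\le L_{n+j}/2$ for all $n$. The same argument gives $\ell_m=O(L_m)$. For arbitrary $\omega$ we still have $\ell_{n+j}/L_{n+j}\le C\ell_n/L_n+C^j$. Using at most $\lceil\sqrt m\rceil$ steps, each of size at most $\lceil\sqrt m\rceil$, we get $\ell_m\le e^{O(\sqrt m)}L_m$. The lower bounds in (1) and (2) now follow from~\eqref{eq:many} and~\eqref{eq:submult}.

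For the upper bounds, define a weighted length $\partial_n$ on $G_n$ by
\[\partial_0(a)=\tfrac12,\qquad\partial_n(a)=\delta_{n-1}(x_n)\quad(n\ge1),\qquad\partial_n(y)=\mu_n(y)-\partial_n(a).\]
If $n\ge1$ and $B=\{1,x_n,y,z\}$, then $\partial_n(y)=\delta_{n-1}(z)$, $\partial_n(z)=\delta_{n-1}(y)$ and $\partial_n(x_n)=2\mu_{n-1}(x_n)=\partial_n(y)+\partial_n(z)$. The weights are therefore positive and satisfy the triangle inequality. So every element has a word of least weight in which $a$ alternates with letters of $B$.

In such a word for $g\in G_{n-1}$, each letter $y\in B$ contributes weight $2\mu_{n-1}(y)$ to the two sections together. Hence
\[\partial_n(g_0)+\partial_n(g_1)\le2\big(\partial_{n-1}(g)+\partial_{n-1}(a)\big).\]
For $g\in G$ with $|g|\le L_m$, iteration gives
\[2^{-m}\sum_{v\in Y^m}\partial_m(g_v)\le|g|+\sum_{n<m}L_n\le2L_m.\]
Also $|h|\le1+2\partial_m(h)/\min_y\mu_m(y)$ for $h\in G_m$. Therefore $\Sigma_m(g)\le5\rho_m2^m$. Lemmas~\ref{lem:count} and~\ref{lem:L} give the upper bounds in (1) and (2). The last claim of (3) follows from (1) and Lemma~\ref{lem:L}(2).\qed

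\subsection{Conjugacy growth and diameters}
Lower bounds for conjugacy growth in branch groups were given by Elisabeth Fink~\cite{Fin14}. It is observed in~\cite{EMST26} that the result of~\cite{EZ20} gives no matching upper bound for the diameters of the congruence quotients. Our elements are explicit enough to determine both quantities.

\begin{corollary}\label{cor}
Let $G$ be the first Grigorchuk group. The number of conjugacy classes that meet the ball of radius $n$ is $\sim e^{n^{\alpha_0}}$. The diameter of $G/(G\cap\Stab(m))$ with respect to $A\cup B$ lies between $C^{-1}\lambda^m$ and $C\lambda^m$ for all $m\ge1$.
\end{corollary}
\begin{proof}
Consider the elements $\prod_{v\in U}t_m\at v$, $U\subseteq Y^m$, which have length $O(\lambda^m)$. Two of them can be conjugate only if the sets $U$ lie in the same $\Aut(\tree)$-orbit. The number $o_m$ of orbits satisfies $o_1=3$ and $o_{m+1}\ge o_m^2/2$, so $o_m\ge(3/2)^{2^{m-1}}$. With Theorem~\ref{thm:binary} this proves the first claim. These $2^{2^m}$ elements are distinct modulo $\Stab(m+2)$, so the upper bound on growth gives the lower bound on the diameter.

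For $n\ge1$ we have $G_n=G$, and $t_n$ is the element $t=(ba)^2$ of the customary notation. Its normal closure contains $G\cap\Stab(3)$ (see~\cite[Chapter~VIII]{Har00}). So modulo $\Stab(4)$, each element of $G\cap\Stab(3)$ is a subproduct of one fixed finite list of conjugates of $t^{\pm1}$. As in Lemma~\ref{lem:list}, each element of $G\cap\Stab(n+3)$ is then congruent modulo $\Stab(n+4)$ to an element of length $O(\ell_n+L_n)=O(\lambda^n)$. Summing over $n<m$ gives the upper bound.
\end{proof}

\section{The Word Growth in the Case of Arbitrary Degree}
In this section $q$, $A$ and $B$ are arbitrary and $\omega$ is $r$-homogeneous. The role of $L_m$ is taken by
\[\Lambda_m=\min\{|g|\mid g\in G,\ \Sigma_m(g)\ge2q^m\},\]
the least length at which the sections on level $m$ can have average length $2$. Since $G_m$ is infinite, Lemma~\ref{lem:lift} and the bound $\Sigma_m(g)\le2|g|$ give
\begin{equation}\label{eq:crude}
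q^m\le\Lambda_m\le3^m(2q^m+1).
\end{equation}

\begin{theorem}[$\Lambda$-Estimate]\label{thm:general}
Let $G_\omega$ be a spinal group with $\omega$ homogeneous, and let $m(n)$ be the least $m$ with $\Lambda_m>n$. For all large $n$,
\[\frac{q^{m(n)}}{(\log n)^C}\le\log\gamma_\omega(n)\le Cq^{m(n)}.\]
\end{theorem}

For periodic $\omega$, call $\eta>0$ a \mathem{shortening constant} if, for some positive multiple $m$ of the period and some $C_0$, we have $\Sigma_m(g)\le\eta^m|g|+C_0$ for all $g\in G$. Let $\eta_\omega$ be the infimum of the shortening constants. By~\eqref{eq:short}, $\eta_\omega\le\eta_r$. Volodymyr Nekrashevych~\cite{Nek26} studies such contraction coefficients for general contracting groups and derives upper bounds on growth from them.

\begin{theorem}[Sharp $\eta$-Estimate]\label{thm:periodic}
For every spinal group with $\omega$ periodic,
\[\lim_{n\to\infty}\frac{\log\log\gamma_\omega(n)}{\log n}=\frac{\log q}{\log q-\log\eta_\omega}.\]
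\end{theorem}

\subsection{The numbers $\Lambda_m$}
If $|g|\le\Lambda_m$, then removing the last letter of $g$ shows that $\Sigma_m(g)\le(2q^m-1)+2\le3q^m$. Lemma~\ref{lem:count} and subadditivity give
\begin{gather}
\log\gamma_\omega(\Lambda_m)\le Cq^m,\label{eq:upper}\\
\Sigma_m(g)\le3q^m(|g|/\Lambda_m+1)\qquad\text{for all }g\in G.\label{eq:linear}
\end{gather}

\begin{lemma}\label{lem:gap}
Suppose that $\Sigma_i(h)\le C_0q^i(|h|/\Theta+1)$ for all $h\in G_m$, and that $q^k\ge2C_0$. Then $\Lambda_{m+i+k}\ge(\Theta/3-1)\Lambda_m$.
\end{lemma}
\begin{proof}
If $g$ attains the minimum defining $\Lambda_{m+i+k}$, then
\[2q^{m+i+k}\le\Sigma_{m+i+k}(g)\le2\Sigma_{m+i}(g)\le q^{i+k}\big(\Sigma_m(g)/\Theta+q^m\big).\]
So $\Sigma_m(g)\ge\Theta q^m$, and we conclude by~\eqref{eq:linear}.
\end{proof}

By~\eqref{eq:short} the lemma applies with $\Theta=(q/\eta_r)^i$ and a fixed $k$. So there are $\theta>q$ and $j_0$ such that
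\begin{equation}\label{eq:gap}
\Lambda_{m+j}\ge\theta^j\Lambda_m\qquad\text{for all $m\ge0$ and $j\ge j_0$}.
\end{equation}
Put $M_m=\max_{0\le k\le m}q^{m-k}\Lambda_k$. Then $q^m\le M_m\le\Lambda_{m+j}$ for all $j\ge j_0$.

\subsection{Mixing a level}
If $G_m$ acts on a set $Z$, then $G$ acts on $Y^m\times Z$ by $(v,z)g=(vg,zg_v)$. By Lemma~\ref{lem:lift} the orbits are the sets $Y^m\times O$, with $O$ an orbit in $Z$. The next lemma replaces Lemma~\ref{lem:diag}. Its proof bounds a spectral gap by the method of paths (see~\cite{DS91}).

\begin{lemma}[Mixing]\label{lem:mix}
Let $m\ge0$ and let $Z$ be a finite $G_m$-set. There is a random element $g$ of $G$ with
\[\Exp|g|\le C(m+1)^6|Z|^4M_m\]
such that $\Prob(xg=x')\ge1/(2|\Omega|)$ whenever $x$ and $x'$ lie in the same orbit $\Omega\subseteq Y^m\times Z$. The constant does not depend on $Z$.
\end{lemma}
\begin{proof}
For $1\le k\le m$, fix a word $w=w_1\cdots w_{\Lambda_k}$ in the generators with $\Sigma_k(w)\ge2q^k$. Let $\cW_k$ be the family of its subwords on the dyadic intervals $(i2^l,(i+1)2^l]\subseteq(0,\Lambda_k]$. By~\eqref{eq:crude}, the number of scales $l$ is bounded by some $R\le C(m+1)$.

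Let the family $\cW$ consist of $q^{m-k}$ copies of $\cW_k$ for each $k$, together with $q^m$ copies of each generator. Its total length is at most $C(m+1)^2M_m$. For a real function $f$ on an orbit $\Omega$ put
\[\cE(f)=\sum_{h\in\cW}\sum_{x\in\Omega}\big(f(x)-f(xh)\big)^2.\]
A \mathem{move} on $\Omega$ either applies a generator, or exchanges the prefixes $0^k$ and $0^{k-1}1$ for some $k\le m$ and leaves everything else unchanged. We claim that
\begin{equation}\label{eq:move}
\big(f(x)-f(x')\big)^2\le2Rq^{-m}\cE(f)\qquad\text{if $x$ and $x'$ differ by a move}.
\end{equation}
This is clear for a generator. For an exchange, let $w$ be the word chosen for $k$, and follow a vertex $v\in Y^k$ under the prefixes of $w$. The section of $w$ at $v$ is the product of the sections of the letters along this trajectory. A non-trivial factor is collected either at $0^k$, and then lies in $B$, or at $0^{k-1}1$, and then lies in $A$. In both cases the letter fixes the vertex.

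Between two consecutive non-trivial factors of different types, the trajectory passes from one of these two vertices to the other, with trivial sections all the way. Call this a crossing. If the section at $v$ has length $n$, the trajectory of $v$ makes at least $n-1$ crossings. So there are at least $\Sigma_k(w)-q^k\ge q^k$ crossings in all.

Cut the time interval of each crossing into at most $2R$ dyadic intervals. As the sections are trivial, each crossing gives a path in $\Omega$ between $x$ and $x'$, with at most $2R$ edges $(y,h)$, where $y\in\Omega$ and $h\in\cW_k$. An edge determines a time and a position, hence the vertex $v$, hence the crossing. So these paths are edge-disjoint. Apply the Cauchy--Schwarz inequality on each path, and sum over the paths and over the $q^{m-k}$ copies of $\cW_k$. This gives~\eqref{eq:move}.

Any point of $\Omega$ can be brought to the form $(0^m,z)$ in at most $3m$ moves. Indeed, an element of $A$ makes the first letter $0$. A prefix $0^ky$ is then changed to $0^{k-1}1y$, to $0^{k-1}10$ by an element of $B$, and to $0^{k+1}$. In the same way, at most three moves apply a given generator of $G_m$ to the second coordinate of $(0^m,z)$. So any two points of $\Omega$ are at most $6m+3|Z|$ moves apart. If $f$ has mean zero, then~\eqref{eq:move} yields
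\[\sum_{x\in\Omega}f(x)^2\le q^m|Z|\,(\max f-\min f)^2\le C(m+1)^3|Z|^3\cE(f).\]

Consider the random walk on $G$ whose step is trivial with probability $1/2$, and is otherwise $h^{\pm1}$, with $h\in\cW$ and the sign uniform. Its transition operator $T$ on $\Omega$ is symmetric and positive semi-definite, and $\langle f-Tf,f\rangle=\cE(f)/(4|\cW|)$. So its spectral gap is at least $1/(C|\cW|(m+1)^3|Z|^3)$. After
\[\big\lceil C|\cW|(m+1)^3|Z|^3\log(2q^m|Z|)\big\rceil\]
steps, all transition probabilities in each orbit $\Omega$ are within $1/(2|\Omega|)$ of $1/|\Omega|$. Let $g$ be the product of these steps. One step has expected length at most $C(m+1)^2M_m/|\cW|$, and the bound on $\Exp|g|$ follows.
\end{proof}

\subsection{Seeds and their descent}
Put $d=c+r$, with $c$ as in Corollary~\ref{cor:full}. A \mathem{standard seed} in $G_n$ is a subset of $G_n$ that consists of
\begin{itemize}
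\item an element $t\at0^d$, where $t$ moves a vertex of level $d$;
\item for each $b\in B$, an element $x_b$ that fixes $0^d$ with section $b$.
\end{itemize}
A \mathem{seed} is a $G_n$-conjugate of a standard seed. Seeds exist, by Corollary~\ref{cor:full} and Lemma~\ref{lem:isol}.

The \mathem{cost} of a family $(X_v)_{v\in Y^m}$ of subsets of $G_m$ is the supremum of the lengths of the elements
\[\prod_{v\in Y^m}f_v\at v,\qquad f_v\in X_v\cup\{1\}.\]
It is infinite if one of them is not in $G$. Cost is unchanged by taking inverses, and it is subadditive under vertexwise unions and products. The conjugate of the family by $g\in G$ has the set $X_v^{g_v}$ at the vertex $vg$, and its cost is larger by at most $2|g|$.

Let $s_m$ be the least cost of a family of seeds indexed by $Y^m$. Then $s_0<\infty$, and if $s_m<\infty$ then
\begin{equation}\label{eq:many2}
\gamma_\omega(s_m)\ge2^{q^m}.
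\end{equation}

\begin{proposition}[Descent of seeds]\label{prop:seeds}
For all $m\ge0$ and $j\ge2d+c$,
\[s_{m+j}\le C(m+j)^2q^j\big(s_m+(m+1)^6q^{8j}M_m\big).\]
\end{proposition}
\begin{proof}
Let $(X_v)$ be a family of seeds of cost $s_m<\infty$. Let $\tau_v\in X_v$ be the conjugate of the element $t\at0^d$. It is supported below a vertex of level $d$, and it moves a vertex of level $2d$.

Let $Q$ be the image of $G_{m+j}$ modulo $\Stab(2d)$. The group $G_m$ acts transitively on $Z=Y^j\times Q$ by $(u,h)g=(ug,hg_u)$, and $|Z|\le Cq^j$. A \mathem{cell} is the set of points of $Z$ whose first coordinate lies below a given vertex of level $2d+c$. The cells have equal size, their number is a constant, and $G_m$ permutes them.

\emph{Step 1: a random conjugate.} Call a pair of points of $Z$ separated if they lie below distinct vertices $u,u'$ of level $2d$. By Lemma~\ref{lem:isol}, $G_m$ contains $P_{m+2d}\at u$ and $P_{m+2d}\at u'$. By Corollary~\ref{cor:full} and Lemma~\ref{lem:lift}, these subgroups move the two points independently to arbitrary points of their cells. So each orbit of separated pairs is a union of products of two cells, and the number of these orbits is bounded.

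For each $v$, the pair $(z,z\tau_v)$ is separated for at least $q^{-2d}|Z|$ points $z$. Hence there are a constant $\varepsilon>0$ and an orbit $O$ of separated pairs such that at least $2\varepsilon q^m|Z|$ of the triples $(v,z,z\tau_v)$ lie in $Y^m\times O$.

Let $g$ be given by Lemma~\ref{lem:mix} for the $G_m$-set $Z\times Z$. Define $\sigma_v\in G_m$ by
\[g\Big(\prod_v\tau_v\at v\Big)g^{-1}=\prod_v\sigma_v\at v.\]
Each $\sigma_v$ is supported below a vertex of level $d$. We have $z\sigma_v=z'$ exactly when $(v,z,z')g$ has the form $(v_1,z_1,z_1\tau_{v_1})$. Therefore
\begin{equation}\label{eq:spread}
\Prob(z\sigma_v=z')\ge\varepsilon/|Z|\qquad\text{for all $v\in Y^m$ and $(z,z')\in O$}.
\end{equation}

\emph{Step 2: transitivity on cells.} We use random subproducts, in the manner of Paul Erd\H os and Alfr\'ed R\'enyi~\cite{ER65}. Take $2N$ independent copies of $g$, and let $\sigma_{v,1},\dots,\sigma_{v,2N}$ be the resulting elements. Fix $v$ and a cell $\cC$, and put $\xi_i=\sigma_{v,2i-1}\sigma_{v,2i}^{-1}$. Since $Z$ is transitive, there is a cell $\cC'$ with $\cC\times\cC'\subseteq O$. Summing over the intermediate point in $\cC'$, we deduce from~\eqref{eq:spread} that
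\[\Prob(z\xi_i=z'')\ge\varepsilon'/|\cC|\qquad\text{for all }z,z''\in\cC,\]
with a constant $\varepsilon'>0$.

For $z\in\cC$ put $U_0=\{z\}$ and $U_{i+1}=U_i\cup(U_i\xi_{i+1}\cap\cC)$. Let $\beta_i=|U_i|/|\cC|$ and $\phi_i=1/\beta_i-1$. Given $U_i$, the expectation of $\beta_{i+1}-\beta_i$ is at least $\varepsilon'\beta_i(1-\beta_i)$. Since $\beta_{i+1}\le2\beta_i$, we have $\phi_i-\phi_{i+1}\ge(\beta_{i+1}-\beta_i)/(2\beta_i^2)$. Hence $\Exp\phi_{i+1}\le(1-\varepsilon'/2)\Exp\phi_i$.

Now $\phi_0\le|Z|$, and $\phi_N\ge1/|Z|$ unless $U_N=\cC$. So the probability that $U_N\ne\cC$ for some $v$ and some starting point $z$ is at most $q^m|Z|^3(1-\varepsilon'/2)^N$. This is less than $1/2$ for some $N\le C(m+j)$. By Markov's inequality we may fix an outcome in which $U_N$ is always the whole cell, and in which the total length of the $2N$ elements is at most twice its expectation.

Let $X'_v$ consist of $X_v$, all subproducts of $\sigma_{v,1}\sigma_{v,2}^{-1}\cdots\sigma_{v,2N-1}\sigma_{v,2N}^{-1}$, and the inverses of these elements. The family $(X'_v)$ has cost at most
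\begin{equation}\label{eq:cost}
C(m+j)\big(s_m+(m+1)^6q^{8j}M_m\big).
\end{equation}
Any point of a cell is sent to any other by an element of $X'_v$. This element can be taken to be supported below the vertex of level $d$ above the cell, since the factors supported elsewhere can be deleted.

\emph{Step 3: one new seed below each vertex.} We claim that for each $v$ there are $u_v\in Y^j$ and a seed $X''_v$ in $G_{m+j}$ such that $X''_v\at u_v$ consists of products of boundedly many elements of $X'_v$. The claim and the transitivity property of Step~2 are invariant under conjugation of $X'_v$ in $G_m$. So we may assume that $X_v$ is standard.

All the points $(0^j,h)$, $h\in Q$, lie in one cell. Thus Lemma~\ref{lem:isol} applies to $X'_v$ with $k_0=d$, $k=j$ and $e=2d$. By Lemma~\ref{lem:lift} it also applies with $k_0=d$, $k=j+d$ and $e=d$.

The group $P_{m+j+d}$ moves a vertex of level $c+1\le d$. So the second application gives a bounded product of the form $(t'\at0^d)\at0^j$, where $t'$ moves a vertex of level $d$.

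Given $b\in B$, choose $1\le i\le r$ with $b\in K_{m+j+c+i}$. Then $b\in G_{m+j}$ acts trivially below $0^{c+i-1}1$. By Corollary~\ref{cor:full}, some $p\in P_{m+j}$ sends this vertex to $0^{c+i}$. The first application gives a bounded product $p'\at0^j$, where $p'$ does the same. So $b^{p'}$ acts trivially below $0^{c+i}$, and $[p',b]=(b^{p'})^{-1}b$ fixes $0^d$ with section $b$. Finally,
\[[p',b]\at0^j=[p'\at0^j,x_b]\]
is a bounded product of elements of $X'_v$. The claim is proved.

\emph{Step 4: filling the level.} We now have a family on level $m+j$ with seeds at the $q^m$ vertices of $V=\{vu_v\mid v\in Y^m\}$, and empty sets elsewhere. Its cost is bounded by~\eqref{eq:cost}, with a larger constant. Let $g$ be given by Lemma~\ref{lem:mix} for the $G_m$-set $Y^j$. Each vertex of level $m+j$ lies in $Vg$ with probability at least $q^{-j}/2$. So $\lceil C(m+j)q^j\rceil$ independent translates of $V$ cover the level with probability greater than $1/2$. Fix such a cover in which the total length of the translating elements is at most twice its expectation. The union of the conjugate families contains a seed at every vertex, and its cost obeys the required bound.
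\end{proof}

\subsection{Proof of Theorem~\ref{thm:general} ($\Lambda$-Estimate)}
The upper bound follows from~\eqref{eq:upper}.

Let $k$ be large, and let $C$ be the constant of Proposition~\ref{prop:seeds}. Since $\theta>q$, we can choose $J=O(\log k)$ with $J\ge\max(j_0,2d+c)$ and $Ck^2(q/\theta)^J\le1/2$. Write $k$ as a sum of integers between $J$ and $2J$. If $m$ and $m+j$ are consecutive partial sums, then Proposition~\ref{prop:seeds} and~\eqref{eq:gap} give
\[\frac{s_{m+j}}{\Lambda_{m+j}}\le\frac12\,\frac{s_m}{\Lambda_m}+Ck^8q^{18J}.\]
Hence $s_k\le k^{O(1)}\Lambda_k$. By~\eqref{eq:many2} and~\eqref{eq:submult}, $\log\gamma_\omega(\Lambda_k)\ge q^k/k^{O(1)}$. Now take $k=m(n)-1$. Then $q^k\le\Lambda_k\le n$, and the lower bound follows.\qed

\subsection{Proof of Theorem~\ref{thm:periodic} (Sharp $\eta$-Estimate)}
By Theorem~\ref{thm:general} it is enough to show that $\Lambda_n^{1/n}\to q/\eta_\omega$.

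Let $\eta<1$ be a shortening constant, with associated $m$ and $C_0\ge1$. Since $G_m=G$, iteration gives $\Sigma_{im}(g)\le\eta^{im}|g|+C_0q^{im}$. By Lemma~\ref{lem:gap}, $\Lambda_{im+k}\ge(q/\eta)^{im}/3-1$ for a fixed $k$ and all $i$. With~\eqref{eq:gap} this yields $\liminf\Lambda_n^{1/n}\ge q/\eta$. In particular $\eta_\omega>0$, by~\eqref{eq:crude}.

Conversely, if $m$ is a positive multiple of the period, then $(3q^m/\Lambda_m)^{1/m}$ is a shortening constant by~\eqref{eq:linear}. So $\Lambda_m\le3(q/\eta_\omega)^m$ for these $m$, and~\eqref{eq:gap} gives $\limsup\Lambda_n^{1/n}\le q/\eta_\omega$.\qed

\section{Closing Remarks and Open Questions}
We have not been able to remove the power of $\log n$ from Theorem~\ref{thm:general}. Part of it comes from the dyadic decomposition in Lemma~\ref{lem:mix}, where crossings of very different durations are used together. Is the degree of growth of a spinal group with periodic $\omega$ always of the form $e^{n^\alpha}$?

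Theorem~\ref{thm:periodic} reduces the computation of the growth exponent to finding the best shortening lemma. For the Grigorchuk $2$-groups the numbers $L_m$ give the answer. We have no closed formula for $\eta_\omega$ in general, even for the Grigorchuk $p$-groups with $p$ odd.

For sequences that are not homogeneous, our results cover only the Grigorchuk $2$-groups, and there they leave a factor $e^{C\sqrt{\log n}}$ in $\log\gamma_\omega(n)$. It would be interesting to know whether $\log\gamma_\omega(n)=q^{(1+o(1))m(n)}$ for every spinal group.

\end{document}
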